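\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\mE{{\mathbb E}}
\def\mP{{\mathbb P}}
\def\mR{{\mathbb R}}
\def\mZ{{\mathbb Z}}
\def\dif{{\mathord{{\rm d}}}}
\def\e{{\mathrm e}}
\def\ii{{\mathrm i}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\def\HS{{\mathrm{HS}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title[Poisson statistics for L\'evy matrices]{Poisson statistics and complete localization for L\'evy matrices at large energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
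For symmetric random matrices with $\alpha$-stable entries, $\alpha\in(0,1)$, we show that the local eigenvalue process
at any fixed, sufficiently large energy converges to a Poisson process, and that a typical eigenvector there is
essentially carried by a bounded number of coordinates. The proof rests on a derivative formula for Gaussian quadratic
forms with frozen variances. It also yields a Wegner estimate on all scales for every $\alpha\in(0,2)$.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

A L\'evy matrix is a real symmetric $N\times N$ matrix with independent $\alpha$-stable entries, scaled by $N^{-1/\alpha}$.
The model was introduced by Cizeau and Bouchaud \cite{CB}, and it is one of the few mean-field ensembles with an Anderson
transition. In the form given to it by Tarquini, Biroli and Tarzia \cite{TBT}, the conjectured picture is as follows.
For $\alpha\in[1,2)$, eigenvectors are delocalized and local eigenvalue statistics are those of the GOE at every finite energy.
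For $\alpha\in(0,1)$, this holds only below a mobility edge. Beyond the edge, eigenvectors should be completely localized and
the local statistics should be Poisson.

The delocalized side is rather well understood. Bordenave and Guionnet \cite{BG1,BG2} obtained the first delocalization bounds.
Aggarwal, Lopatto and Yau \cite{ALY} proved GOE statistics for $\alpha\in(1,2)$, and at small energies for almost every $\alpha$.
On the localized side, Poisson statistics are known for the extreme eigenvalues, which are of order $N^{1/\alpha}$ and come from the
largest entries of the matrix \cite{So,ABP}. At large energies of order one and for $\alpha<2/3$, it was shown in \cite{BG1} that the
eigenvector mass, averaged over a mesoscopic window, is carried by $N^{1-\delta}$ coordinates. Aggarwal, Bordenave and
Lopatto \cite{ABL} established the predicted equation for the mobility edge and proved localization at large energies for all
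$\alpha<1$. Localization there means that an inverse participation ratio, formed from the mass averaged over a window, diverges
when first $N\to\infty$ and then the window shrinks. These results do not reach the scale $1/N$ of the eigenvalue spacing.
To our knowledge, neither Poisson statistics nor localization on a bounded number of coordinates has been proved at any
fixed energy, for any $\alpha$.

The purpose of this paper is to prove both, for every $\alpha\in(0,1)$ and all sufficiently large energies.
Let $W$ be a standard one-dimensional Brownian motion, and let $S>0$ be an independent random variable such that
\begin{enumerate}[{\bf (H)}]
\item for some $\alpha\in(0,2)$,
$$
\lim_{u\to\infty}u^{\alpha/2}\,\mP(S>u)\in(0,\infty)\quad\mbox{and}\quad \mE S^{-1/2}<\infty.
$$
\end{enumerate}
If $S$ is the value at time $1$ of an $\alpha/2$-stable subordinator, then {\bf (H)} holds and $W_S$ is symmetric $\alpha$-stable.
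Let $\{X_{ij}\}_{i\leq j}$ be independent copies of $W_S$, put $X_{ji}:=X_{ij}$, and define
$$
H:=\big(N^{-1/\alpha}X_{ij}\big)_{1\leq i,j\leq N}.
$$
Almost surely the spectrum of $H$ is simple. We write $u_\lambda$ for a unit eigenvector belonging to $\lambda\in\spec H$,
and $\|u\|_s^s:=\sum_j|u(j)|^s$.

We use one result on the global spectrum, due to Ben Arous and Guionnet \cite{BAG} and Belinschi, Dembo and Guionnet \cite{BDG}.
It applies because $u^\alpha\mP(|W_S|>u)$ has a positive finite limit under {\bf (H)}.
\begin{enumerate}[{\bf (G)}]
\item As $N\to\infty$, the measure $N^{-1}\mE\sum_{\lambda\in\spec H}\delta_\lambda$ converges weakly to a probability measure.
On $\mR\setminus\{0\}$ the limit has a continuous density $\rho$, and $|x|^{1+\alpha}\rho(x)$ tends to a positive constant as $|x|\to\infty$.
\end{enumerate}

Our main results are the following.

\begin{theorem}\label{Main}
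Assume {\bf (H)} with $\alpha\in(0,1)$. There is an $E_0<\infty$, depending only on the law of $S$, such that for every $E$ with $|E|>E_0$,
the point process
$$
\sum_{\lambda\in\spec H}\delta_{N(\lambda-E)}
$$
converges in distribution, as $N\to\infty$, to the Poisson process on $\mR$ with constant intensity $\rho(E)>0$.
\end{theorem}

\begin{theorem}\label{Loc}
Assume {\bf (H)}. The constants $C$ and $E_1$ below do not depend on $N$ or $I$.

(i) If $\alpha\in(0,2)$, then for every Borel set $I\subset\mR$,
\begin{align}
\mE\,\#(I\cap\spec H)\leq CN\int_I\frac{\dif\lambda}{|\lambda|}.\label{Weg}
\end{align}

(ii) If $0<\alpha<s<1$, then there is an $E_1\geq1$ such that for every Borel set $I\subset\{|\lambda|\geq E_1\}$,
\begin{align}
\mE\sum_{\lambda\in I\cap\spec H}\|u_\lambda\|_s^s\leq CN|I|\label{Ls}
\end{align}
and
\begin{align}
\mE\sum_{j}\sup_{t\in\mR}\Big|\big(\e^{\ii tH}1_I(H)\big)_{1j}\Big|\leq C|I|.\label{Dyn}
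\end{align}
\end{theorem}

\begin{remark}\rm
If $\|u\|_s^s\leq K$, then the $m$-th largest coordinate of $u$ has modulus at most $(K/m)^{1/s}$, and the $\ell^2$-mass outside the $m$
largest coordinates is at most $K^{2/s}m^{1-2/s}$, whatever $N$ is. By (\ref{Ls}), the expected number of eigenvalues in $I$ whose
eigenvector violates this is at most $CN|I|/K$. This is the sense in which localization is complete.
We do not prove that $E_0$ or $E_1$ can be lowered to the mobility edge of \cite{TBT,ABL}.
\end{remark}

Let us explain the idea of the proof. For the Anderson model, localization and Poisson statistics follow from the fractional moment
method of Aizenman and Molchanov \cite{AM} and from Minami's estimate \cite{Mi}. Both start by averaging over a diagonal entry whose density
is bounded. The diagonal entries of $H$ have density of order $N^{1/\alpha}$, so this gives no uniform bound. The averaging has to come instead
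from the quadratic form in Schur's formula
$$
(H-\lambda)^{-1}_{11}=\frac{1}{H_{11}-\lambda-\<\xi,A\xi\>},
$$
where $\xi$ is the rest of the first row and $A$ is the resolvent of the minor. For real $\lambda$, the matrix $A$ is indefinite, and we have no
a priori control on it. We therefore need a bound for the density of $\<\xi,A\xi\>$ which holds for \emph{every} symmetric $A$ and in every dimension.

For this we borrow the method by which Zhang \cite{Zh} proved a Bismut--Elworthy--Li formula for SDEs driven by $W_{S_t}$.
One freezes the clock, integrates by parts in the resulting Gaussian space, and then averages the weight over the clock.
In our setting the weight is the trace of a matrix $M$, whereas the Gaussian calculation controls only the Hilbert--Schmidt norm of $M$.
The heavy tail of the clock closes this gap: after averaging, $|M_{jj}|$ and $|M_{jj}|^2$ have comparable size.
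We note that a Gaussian representation of \emph{positive} quadratic forms in stable vectors was used in \cite{BG1}, where Wegner estimates
on mesoscopic scales are also proved.

The paper is arranged as follows. Section 2 contains the derivative formula for a fixed clock. In Section 3 we average over the clock and obtain
the density estimates. Theorem \ref{Loc} is proved in Section 4, and Theorem \ref{Main} in Section 5. Unless stated otherwise, $C$ denotes a constant
which depends only on the law of $S$ and on $s$.

\section{Derivative formula for quadratic forms under a nonrandom clock}

Throughout this section, $A$ is a real symmetric $n\times n$ matrix and $\ell=(\ell_1,\dots,\ell_n)\in[0,\infty)^n$ is fixed.
Let $g$ be a standard Gaussian vector in $\mR^n$, and let $\mE^\ell$ denote the expectation over $g$. Put
$$
\xi_k:=\sqrt{\ell_k}\,g_k,\qquad B_{jk}:=\sqrt{\ell_j\ell_k}\,A_{jk},\qquad Q:=\<\xi,A\xi\>=\<g,Bg\>.
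$$
For $t\in\mR$ define
$$
\varphi:=\mE^\ell\e^{\ii tQ},\qquad R:=(I-2\ii tB)^{-1},\qquad M:=I-R,
$$
and
$$
\Lambda:=\sum_{j=1}^n|M_{jj}|,\qquad Z:=|\varphi|^{1/4}(1+\Lambda)^2.
$$
We write $\p:=t\frac{\dif}{\dif t}$. The operator, Hilbert--Schmidt and trace norms of matrices are denoted by
$\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_{\tr}$.

The goal of this section is the following result.

\begin{theorem}\label{Der}
We have
\begin{align}
\mE^\ell\big(gg^{\mathsf T}\e^{\ii tQ}\big)=\varphi R,\qquad \p\varphi=-\tfrac12\varphi\tr M.\label{For}
\end{align}
Moreover, let $w=c+\<g,Kg\>$, where $c\geq0$ and $K$ is a nonnegative definite matrix. Then, with an absolute constant $C$,
\begin{align}
\big|\p^j\,\mE^\ell\big(w\e^{\ii tQ}\big)\big|\leq C|\varphi|^{1/2}Z\,\mE^\ell w,\qquad j=0,1,2.\label{Sym}
\end{align}
\end{theorem}

We begin with some elementary bounds.

\begin{lemma}\label{Le1}
We have $\|R\|\leq1$, $\|M\|\leq1$, and for each $k$,
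\begin{align}
\|M\|_\HS^2\leq4\log\frac1{|\varphi|},\qquad |\varphi|^{1/2}\leq2\big(1+|tA_{kk}|\ell_k\big)^{-1/4}.\label{E1}
\end{align}
\end{lemma}
\begin{proof}
Let $\beta_1,\dots,\beta_n$ be the eigenvalues of $2tB$. The matrices $R$ and $M$ are normal, with eigenvalues $1/(1-\ii\beta_j)$ and
$-\ii\beta_j/(1-\ii\beta_j)$. Diagonalizing $Q$, we get
\begin{align}
|\varphi|=|\det(I-2\ii tB)|^{-1/2}=\prod_j(1+\beta_j^2)^{-1/4}.\label{E2}
\end{align}
The first inequality in (\ref{E1}) follows from $\beta^2/(1+\beta^2)\leq\log(1+\beta^2)$. The second follows from
$|\varphi|^{-4}\geq1+4t^2\|B\|_\HS^2\geq\frac12(1+|tA_{kk}|\ell_k)^2$.
\end{proof}

{\bf Proof of Theorem \ref{Der}}: Gaussian integration by parts gives
$$
\mE^\ell\big(g_jg_k\e^{\ii tQ}\big)=\delta_{jk}\varphi+2\ii t\,\mE^\ell\big((Bg)_jg_k\e^{\ii tQ}\big),
$$
which is the first identity in (\ref{For}). Since $2\ii tBR=-M$, it follows that
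$\p\varphi=\ii t\varphi\tr(BR)=-\frac12\varphi\tr M$. We also have $\p M=-\p R=MR=M-M^2$, and hence
$$
\p^2\varphi=\varphi\Big(\tfrac14(\tr M)^2-\tfrac12\tr M+\tfrac12\tr M^2\Big).
$$
By Lemma \ref{Le1}, for $j=0,1,2$ we have $\|\p^jR\|\leq2$ and
$$
|\p^j\varphi|\leq|\varphi|\big((1+\Lambda)^2+\|M\|_\HS^2\big)\leq C|\varphi|^{3/4}(1+\Lambda)^2=C|\varphi|^{1/2}Z.
$$
Finally, $\mE^\ell(w\e^{\ii tQ})=\varphi\,(c+\tr(KR))$ and $\mE^\ell w=c+\tr K$. So (\ref{Sym}) follows from Leibniz's rule. \qed

\medskip

To average over the clock, we must know how these objects depend on a single $\ell_j$.
A superscript $(j)$ indicates that $\ell_j$ has been replaced by $0$.

\begin{lemma}\label{Le2}
For each $j$ we have $|\Lambda-\Lambda^{(j)}|\leq4$. There is a complex number $z_j$, not depending on $\ell_j$, such that $\re z_j\geq0$ and
\begin{align}
|\varphi|=\frac{|\varphi^{(j)}|}{|1+\ell_jz_j|^{1/2}},\qquad M_{jj}=\frac{\ell_jz_j}{1+\ell_jz_j}.\label{E3}
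\end{align}
\end{lemma}
\begin{proof}
The matrix $B-B^{(j)}$ has rank at most $2$. Hence $R-R^{(j)}$ has rank at most $2$ and norm at most $2$, and
$|\Lambda-\Lambda^{(j)}|\leq\|R-R^{(j)}\|_{\tr}\leq4$.

Let $a\in\mR^n$ have entries $a_k=\sqrt{\ell_k}A_{jk}$ for $k\neq j$, and $a_j=0$. By Schur's formula,
$$
\frac1{R_{jj}}=\frac{\det(I-2\ii tB)}{\det(I-2\ii tB^{(j)})}=1+\ell_jz_j,\qquad
z_j:=-2\ii tA_{jj}+4t^2a^{\mathsf T}R^{(j)}a.
$$
Since $\re R^{(j)}=(I+4t^2(B^{(j)})^2)^{-1}$ is positive definite, $\re z_j\geq0$. Now (\ref{E3}) follows from (\ref{E2}).
\end{proof}

\section{Density estimates for heavy-tailed quadratic forms}

From now on $\ell_1,\dots,\ell_n$ are independent copies of $N^{-2/\alpha}S$, independent of $g$. Thus the $\xi_k$ are distributed as the entries of $H$.
By {\bf (H)}, for all $u>0$ and $c\geq0$,
\begin{align}
\mP(\ell_k>u)\leq\frac{C}{Nu^{\alpha/2}},\qquad \mE(1\wedge c\ell_k)\leq\frac{Cc^{\alpha/2}}N,\qquad
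\mP(|\xi_k|>u)\leq\frac{C}{Nu^{\alpha}}.\label{Tail}
\end{align}
Let $p$ be the density of $\xi_1$ and $\hat p(t):=\mE\e^{-t^2\ell_1/2}$ its characteristic function. The function $\hat p$ vanishes at infinity,
and it is integrable because $\mE S^{-1/2}<\infty$. Also $|\p^j\hat p|\leq C$ for $j=0,1,2$, uniformly in $N$, because $y\e^{-y}$ and $y^2\e^{-y}$ are bounded on $[0,\infty)$.
For any integrable random variable $w$,
\begin{align}
\mE\big(w\,p(x+Q)\big)=\frac1{2\pi}\int_\mR\e^{\ii tx}\hat p(t)\,\mE\big(w\e^{\ii tQ}\big)\dif t.\label{Inv}
\end{align}
Note that $\mE p(x+Q)$ is the density at $x$ of $h-Q$, where $h$ is a further independent copy of $\xi_1$.
We fix a smooth function $\chi:\mR\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

\begin{theorem}\label{Den}
Assume {\bf (H)}. The following bounds hold for all $x\neq0$, with constants independent of $N$, $n$ and $A$.

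(i) We have $\mE p(x+Q)\leq C/|x|$, and for every $T>0$,
\begin{align}
\left|\mE p(x+Q)-\frac1{2\pi}\int_\mR\chi(t/T)\e^{\ii tx}\hat p(t)\,\mE\e^{\ii tQ}\dif t\right|\leq\frac{C}{Tx^2}.\label{D1}
\end{align}

(ii) For every nonnegative definite matrix $K$,
\begin{align}
\mE\Big(\big(1\wedge\<\xi,K\xi\>\big)p(x+Q)\Big)\leq\frac C{|x|}\left(\frac1N\sum_kK_{kk}^{\alpha/2}\right)^{1/2}.\label{D2}
\end{align}

(iii) Let $\alpha<s<1\wedge(\alpha+\frac12)$ and $\kappa:=(s-\alpha)/2$. If $A_{kk}\neq0$, then
\begin{align}
\mE\big(|\xi_k|^sp(x+Q)\big)\leq\frac CN|x|^{\kappa-1}|A_{kk}|^{-\kappa}.\label{D3}
\end{align}
\end{theorem}

We prepare the proof with three lemmas. The first is where the heavy tail is used.

\begin{lemma}\label{Le3}
For every complex $z$ with $\re z\geq0$,
$$
\mE\left(\left|\frac{Sz}{1+Sz}\right||1+Sz|^{-1/4}\right)\leq C\,\mE\left(\left|\frac{Sz}{1+Sz}\right|^2|1+Sz|^{-1/4}\right).
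$$
\end{lemma}
\begin{proof}
We may assume $c:=|z|>0$. Since $(1+cS)/\sqrt2\leq|1+Sz|\leq1+cS$, it is enough to show $I_1\leq CI_2$, where
$$
I_m:=\mE\big((1\wedge cS)^m(1+cS)^{-1/4}\big).
$$
By {\bf (H)} there are $L>1$ and $c_0>0$ such that $\mP(u<S\leq Lu)\geq c_0u^{-\alpha/2}$ for all $u\geq1$.
If $c\leq1$, then
$$
I_1\leq\mE(1\wedge cS)\leq Cc^{\alpha/2},\qquad I_2\geq(1+L)^{-1/4}\,\mP(1<cS\leq L)\geq c^{\alpha/2}/C.
$$
If $c>1$, then
$$
I_1\leq c^{-1/4}\,\mE S^{-1/4},\qquad I_2\geq(1+Lc)^{-1/4}\,\mP(1<S\leq L)\geq c^{-1/4}/C.
$$
This proves the lemma.
\end{proof}

\begin{lemma}\label{Le4}
For all $t\in\mR$ and all $k$, we have $\mE Z^2\leq C$ and $\mE(Z\,|\,\ell_k)\leq C$.
\end{lemma}
\begin{proof}
Put $J:=\mE\big(|\varphi|^{1/2}(\Lambda+8)^4\big)$, which is finite since $\Lambda\leq n$. We use Lemma \ref{Le2}, and in the $j$-th term below we
apply Lemma \ref{Le3} conditionally on $(\ell_i)_{i\neq j}$, with $z=N^{-2/\alpha}z_j$. This gives
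\begin{align*}
\mE\big(|\varphi|^{1/2}\Lambda^4\big)
&\leq\sum_j\mE\big(|\varphi|^{1/2}|M_{jj}|(\Lambda^{(j)}+4)^3\big)\\
&\leq C\sum_j\mE\big(|\varphi|^{1/2}|M_{jj}|^2(\Lambda^{(j)}+4)^3\big)\\
&\leq C\,\mE\big(|\varphi|^{1/2}\|M\|_\HS^2(\Lambda+8)^3\big)
\leq C\Big(\mE\big(|\varphi|^{1/2}\|M\|_\HS^8\big)\Big)^{1/4}J^{3/4}.
\end{align*}
By (\ref{E1}), $|\varphi|^{1/2}\|M\|_\HS^8$ is bounded by an absolute constant. Hence $J\leq C+CJ^{3/4}$, and so $\mE Z^2\leq J\leq C$.

Lemma \ref{Le2} also gives $Z\leq25Z^{(k)}$. The variable $Z^{(k)}$ is independent of $\ell_k$. It is the variable $Z$ of the matrix obtained from $A$
by setting the $k$-th row and column equal to zero. Thus the second bound follows from the first.
\end{proof}

\begin{lemma}\label{Le5}
Let $m\in L^1(\mR)$ be of class $C^2$ on $\mR\setminus\{0\}$ and vanish at infinity. Suppose that for some $a,b\geq0$,
$$
|\p^jm(t)|\leq a(1+b|t|)^{-1/4},\qquad j=0,1,2.
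$$
Then for $x\neq0$ and $T>0$,
\begin{align}
\left|\int_\mR(1-\chi(t/T))\e^{\ii tx}m(t)\dif t\right|&\leq\frac{Ca}{Tx^2}(1+bT)^{-1/4},\label{F1}\\
\left|\int_\mR\e^{\ii tx}m(t)\dif t\right|&\leq\frac{Ca}{|x|}\Big(1+\frac b{|x|}\Big)^{-1/4}.\label{F2}
\end{align}
\end{lemma}
\begin{proof}
The second derivative of $(1-\chi(t/T))m(t)$ vanishes for $|t|<T$, and elsewhere it is bounded by $Ca(1+bT)^{-1/4}t^{-2}$.
Two integrations by parts give (\ref{F1}). Since $\int_{|t|\leq2T}|m(t)|\dif t\leq CaT(1+bT)^{-1/4}$, the choice $T=1/|x|$ gives (\ref{F2}).
\end{proof}

{\bf Proof of Theorem \ref{Den}}: In each case we apply Lemma \ref{Le5} to the integral in (\ref{Inv}). Differentiation under the expectation
over the clock is justified by (\ref{Sym}) and $Z\leq(1+n)^2$.

(i) Take $w=1$. By (\ref{Sym}) and Lemma \ref{Le4}, the hypothesis of Lemma \ref{Le5} holds with $a=C$ and $b=0$.

(ii) Put $U:=\mE^\ell\<\xi,K\xi\>=\sum_kK_{kk}\ell_k$. Take $w=\<\xi,K\xi\>$ if $U\leq1$, and $w=1$ otherwise. For fixed $\ell$ this weight has the form
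required in Theorem \ref{Der}. Moreover $w\geq1\wedge\<\xi,K\xi\>$ and $\mE^\ell w=1\wedge U$. By (\ref{Tail}),
\begin{align}
\mE\big(1\wedge\<\xi,K\xi\>\big)\leq\mE(1\wedge U)\leq\frac CN\sum_kK_{kk}^{\alpha/2}.\label{D4}
\end{align}
By (\ref{Sym}), the Cauchy--Schwarz inequality and Lemma \ref{Le4}, we may take $a=C(\mE(1\wedge U))^{1/2}$ and $b=0$. This yields (\ref{D2}).

(iii) Condition on $\ell_k$ and take $w=1+g_k^2\geq|g_k|^s$. By (\ref{Sym}), (\ref{E1}) and Lemma \ref{Le4}, we may take $a=C$ and $b=|A_{kk}|\ell_k$.
With $L:=|x|/|A_{kk}|$, we obtain from (\ref{F2}) and (\ref{Tail}) that
\begin{align*}
\mE\big(|\xi_k|^sp(x+Q)\big)&\leq\frac C{|x|}\,\mE\Big(\ell_k^{s/2}(1+\ell_k/L)^{-1/4}\Big)\\
&\leq\frac C{|x|}\sum_{m\in\mZ}(2^mL)^{s/2}(1+2^m)^{-1/4}\,\mP(\ell_k>2^mL)\\
&\leq\frac{CL^\kappa}{N|x|}\sum_{m\in\mZ}2^{m\kappa}(1+2^m)^{-1/4}.
\end{align*}
The last series converges because $0<\kappa<1/4$. \qed

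\section{Proof of Theorem \ref{Loc}}

For $1\leq n\leq N$, let $H_n:=(N^{-1/\alpha}X_{ij})_{1\leq i,j\leq n}$. We shall prove (\ref{Weg}) and (\ref{Ls}) for every $H_n$, with the same right hand sides.
Write
$$
H_n=\begin{pmatrix}h&\xi^{\mathsf T}\\ \xi&H'\end{pmatrix},\qquad A_\lambda:=(H'-\lambda)^{-1},\qquad Q_\lambda:=\<\xi,A_\lambda\xi\>.
$$
Here $h,\xi,H'$ are independent, $H'$ has the law of $H_{n-1}$, and $Q_\lambda=0$ if $n=1$.
Theorem \ref{Den} will always be applied conditionally on $H'$.

The entries have a joint density, so they almost surely avoid the zero set of any nonzero polynomial. In particular, $H_n$ and $H'$ almost surely
have simple and disjoint spectra. Likewise, a fixed real $\lambda$ is almost surely not an eigenvalue of any principal submatrix of $H_n$, and then all the
diagonal resolvent entries used below are finite and nonzero.

Let $H^\lambda$ be the matrix obtained from $H_n$ by replacing $h$ with $\lambda+Q_\lambda$. The next lemma is a version of the classical spectral averaging
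formula for rank one perturbations (cf. \cite{SW}).

\begin{lemma}\label{Le6}
For every nonnegative Borel function $\Phi$,
\begin{align}
\mE\sum_{\lambda\in\spec H_n}u_\lambda(1)^2\,\Phi(\lambda,H_n)=\int_\mR\mE\Big(p(\lambda+Q_\lambda)\Phi(\lambda,H^\lambda)\Big)\dif\lambda.\label{SA}
\end{align}
Moreover, almost surely $u_\lambda=u_\lambda(1)\,(1,-A_\lambda\xi)$ for every $\lambda\in\spec H_n$.
\end{lemma}
\begin{proof}
Fix $H'$ and $\xi$ such that $\xi$ is not orthogonal to any eigenvector of $H'$, as is almost surely the case.
The function $\theta(\lambda):=\lambda+Q_\lambda$ has derivative $1+|A_\lambda\xi|^2$, and maps each component of $\mR\setminus\spec H'$ bijectively onto $\mR$.
The eigenvalues of $H_n$ are the $n$ solutions of $\theta(\lambda)=h$, with eigenvectors $(1,-A_\lambda\xi)$. Hence $u_\lambda(1)^2=1/\theta'(\lambda)$.
We integrate against $p(h)\dif h$ and substitute $h=\theta(\lambda)$ on each component. This gives (\ref{SA}).
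\end{proof}

Until further notice, let $\alpha<s<1\wedge(\alpha+\frac12)$, and put
$$
\kappa:=\frac{s-\alpha}2,\qquad r:=\frac{s+\alpha}2.
$$
Thus $0<\kappa<r<1$, $r+\kappa=s$ and $r-\kappa=\alpha$. We now prove a fractional moment bound in the spirit of \cite{AM}.
The weight $|G_{11}|^{-\kappa}$ compensates for the large entries of $H$. Related powers occur in the analysis of the limiting tree in \cite{TBT,ABL}.

\begin{proposition}\label{FM}
For real $\lambda$, let $G:=(H_n-\lambda)^{-1}$ and
$$
F_n(\lambda):=\mE\left(|G_{11}|^{-\kappa}\sum_{j=1}^n|G_{1j}|^s\right).
$$
There is an $E_1\geq1$ such that $F_n(\lambda)\leq C$ whenever $|\lambda|\geq E_1$ and $1\leq n\leq N$.
\end{proposition}
\begin{proof}
Put $F_0:=0$ and $A:=A_\lambda$, and let $Ae_k$ denote the $k$-th column of $A$. By Schur's formula, $G_{11}=(h-Q_\lambda-\lambda)^{-1}$, and the first row of $G$ is
$G_{11}(1,-A\xi)$. Since $s<1$,
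\begin{align}
\|A\xi\|_s^s\leq\sum_k|\xi_k|^s\|Ae_k\|_s^s.\label{L1}
\end{align}
Therefore
\begin{align}
F_n(\lambda)\leq\mE|G_{11}|^r+\sum_k\mE\big(|G_{11}|^r|\xi_k|^s\|Ae_k\|_s^s\big).\label{L2}
\end{align}
By Theorem \ref{Den}(i), the density of $h-Q_\lambda$ at $x$ is at most $C/|x|$. Hence
$$
\mE|G_{11}|^r\leq\Big(\frac2{|\lambda|}\Big)^r+C\int_{|x-\lambda|<|\lambda|/2}\frac{\dif x}{|x-\lambda|^r|x|}\leq C|\lambda|^{-r}.
$$
Similarly, by (\ref{D3}),
\begin{align*}
\mE\big(|G_{11}|^r|\xi_k|^s\,\big|\,H'\big)&=\int_\mR|x-\lambda|^{-r}\,\mE\big(|\xi_k|^sp(x+Q_\lambda)\,\big|\,H'\big)\dif x\\
&\leq\frac CN|A_{kk}|^{-\kappa}\int_\mR|x-\lambda|^{-r}|x|^{\kappa-1}\dif x\leq\frac CN|A_{kk}|^{-\kappa}|\lambda|^{-\alpha}.
\end{align*}
The law of $H'$ is invariant under permutations of the indices, so that
\begin{align}
\frac1N\sum_k\mE\big(|A_{kk}|^{-\kappa}\|Ae_k\|_s^s\big)=\frac{n-1}NF_{n-1}(\lambda)\leq F_{n-1}(\lambda).\label{L3}
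\end{align}
Inserting these bounds into (\ref{L2}), we find a constant $C_1$ such that
$$
F_n(\lambda)\leq C_1|\lambda|^{-r}+C_1|\lambda|^{-\alpha}F_{n-1}(\lambda).
$$
Choose $E_1\geq1$ with $C_1E_1^{-\alpha}\leq1/2$. Induction on $n$ gives $F_n(\lambda)\leq2C_1$ for $|\lambda|\geq E_1$.
\end{proof}

{\bf Proof of Theorem \ref{Loc}}: (i) We have $\sum_ju_\lambda(j)^2=1$. By permutation invariance and (\ref{SA}),
\begin{align}
\mE\,\#(I\cap\spec H_n)=n\int_I\mE p(\lambda+Q_\lambda)\dif\lambda.\label{DOS}
\end{align}
Thus (\ref{Weg}) follows from Theorem \ref{Den}(i), for every $\alpha\in(0,2)$.

(ii) For a unit vector $u$, the quantity $\|u\|_s^s$ is nonincreasing in $s$. So we may assume $s<\alpha+\frac12$.
Apply (\ref{SA}) with $\Phi=1_I(\lambda)(1+\|A_\lambda\xi\|_s^s)$, which does not depend on $h$. At an eigenvalue it equals $1_I(\lambda)\|u_\lambda\|_s^s/|u_\lambda(1)|^s$.
By (\ref{L1}), Theorem \ref{Den}(i) and (iii), (\ref{L3}) and Proposition \ref{FM},
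$$
\mE\sum_{\lambda\in I\cap\spec H_n}|u_\lambda(1)|^{2-s}\|u_\lambda\|_s^s
\leq C\int_I\Big(|\lambda|^{-1}+|\lambda|^{\kappa-1}F_{n-1}(\lambda)\Big)\dif\lambda\leq C|I|.
$$
The same bound holds with any other coordinate in place of the first. Summing over the coordinates, we get
\begin{align}
\mE\sum_{\lambda\in I\cap\spec H_n}\|u_\lambda\|_{2-s}^{2-s}\,\|u_\lambda\|_s^s\leq CN|I|.\label{L4}
\end{align}
Since $\|u_\lambda\|_{2-s}\geq1$, this proves (\ref{Ls}). The left hand side of (\ref{Dyn}) is at most
$$
\mE\sum_{\lambda\in I\cap\spec H}|u_\lambda(1)|\,\|u_\lambda\|_1=\frac1N\,\mE\sum_{\lambda\in I\cap\spec H}\|u_\lambda\|_1^2.
$$
By the Cauchy--Schwarz inequality, $\|u\|_1^2\leq\|u\|_{2-s}^{2-s}\|u\|_s^s$. So (\ref{Dyn}) also follows from (\ref{L4}). \qed

\section{Proof of Theorem \ref{Main}}

Fix $s\in(\alpha,1)$, and let $E_1$ be as in Theorem \ref{Loc}. By {\bf (G)} we can choose $E_0\geq E_1$ such that $\rho(x)>0$ for $|x|>E_0$.
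Fix $E$ with $|E|>E_0$, and an interval
$$
J:=[E-\delta_0,E+\delta_0]\subset\{|\lambda|\geq E_0\},\qquad0<\delta_0\leq\tfrac12.
$$
In this section constants may also depend on $J$. We keep the notation of Section 4 and take $n=N-m$, where $m\geq0$ is fixed as $N\to\infty$. Define
$$
\rho_N(\lambda):=\mE\big(p(\lambda+Q_\lambda)\,\big|\,H'\big).
$$
By Theorem \ref{Den}(i), $\rho_N(\lambda)\leq C$ for $\lambda\in J$.

We shall show that $\rho_N(\lambda)$ is asymptotically deterministic, and that near $E$ the spectrum of $H^\lambda$ is asymptotically that of $H'$ together with the
point $\lambda$. Then (\ref{SA}) becomes an approximate form of Mecke's equation \cite{Me} for the Poisson process. Localization enters only through the following lemma.

\begin{lemma}\label{Le7}
For a Borel function $q:\mR\to[0,\infty)$, put
$$
\eps(q):=\left(\int_Jq(\nu)^{s/2}\dif\nu\right)^{\alpha/s}+\sup_{\nu\notin J}q(\nu)^{\alpha/2},\qquad Y_q:=1\wedge\<\xi,q(H')\xi\>.
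$$
Then $\mE Y_q\leq C\eps(q)$, and $\mE\big(Y_q\,p(\lambda+Q_\lambda)\big)\leq C\eps(q)^{1/2}$ for $\lambda\in J$.
\end{lemma}
\begin{proof}
Let $K:=q(H')$. By (\ref{D4}), (\ref{D2}) and Jensen's inequality, it suffices to show that $N^{-1}\mE\sum_kK_{kk}^{\alpha/2}\leq C\eps(q)$.
Let $u'_\nu$ be the unit eigenvectors of $H'$, and put $y_k:=\sum_{\nu\in J\cap\spec H'}q(\nu)u'_\nu(k)^2$. Then
$K_{kk}^{\alpha/2}\leq y_k^{\alpha/2}+\sup_{\nu\notin J}q(\nu)^{\alpha/2}$. By H\"older's inequality and (\ref{Ls}) for $H'$,
\begin{align*}
\left(\frac1N\,\mE\sum_ky_k^{\alpha/2}\right)^{s/\alpha}&\leq\frac1N\,\mE\sum_ky_k^{s/2}\\
&\leq\frac1N\,\mE\sum_{\nu\in J\cap\spec H'}q(\nu)^{s/2}\|u'_\nu\|_s^s\leq C\int_Jq(\nu)^{s/2}\dif\nu.
\end{align*}
This is the required bound.
\end{proof}

\begin{lemma}\label{Le8}
If $\lambda_N\to E$, then $\mE|\rho_N(\lambda_N)-\rho(E)|\to0$.
\end{lemma}
\begin{proof}
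Fix $\eta\in(0,\delta_0/2)$. Put $T:=\eta^{-\alpha/6}$, $L:=\eta^{-1/2}$, and
$$
\bar A:=\re(H'-E-\ii\eta)^{-1},\qquad\bar\xi_k:=\xi_k1_{\{|\xi_k|\leq L\}},\qquad
\psi(t):=\mE\big(\e^{\ii t\<\bar\xi,\bar A\bar\xi\>}\,\big|\,H'\big).
$$
Let $|\lambda-E|\leq\eta$ and $|t|\leq2T$. By the spectral theorem, $|Q_\lambda-\<\xi,\bar A\xi\>|\leq\<\xi,q(H')\xi\>$ almost surely, where
$$
q(\nu):=\frac{2\eta}{|\nu-\lambda|\,|\nu-E|}\quad\mbox{for }\nu\notin\{\lambda,E\},\qquad q(\lambda):=q(E):=0.
$$
Since $s<1$, the Cauchy--Schwarz inequality gives $\int_Jq^{s/2}\leq C\eta^{s/2}$. Also $q\leq C\eta$ outside $J$. Thus $\eps(q)\leq C\eta^{\alpha/2}$.
By (\ref{Tail}), $\mP(\bar\xi\neq\xi)\leq CL^{-\alpha}=C\eta^{\alpha/2}$. Hence, by Lemma \ref{Le7},
\begin{align}
\mE\Big|\mE\big(\e^{\ii tQ_\lambda}\,\big|\,H'\big)-\psi(t)\Big|\leq CT\eta^{\alpha/2}.\label{P1}
\end{align}

Next we use the usual rank argument for concentration (cf. \cite{BG1}). The matrix $H'$ is a function of its $n-1$ independent half-rows $(H'_{ij})_{j\leq i}$.
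If one of them is changed, then $(H'-E-\ii\eta)^{-1}$ changes by a matrix of rank at most $2$ and norm at most $2/\eta$. So $\bar A$ changes by a real symmetric
matrix $D$ with $\|D\|_{\tr}\leq4/\eta$. The $\bar\xi_k$ are independent and centred, and $\mE\bar\xi_k^2\leq CL^{2-\alpha}/N$ by (\ref{Tail}).
Thus $\psi(t)$ changes by at most
$$
|t|\,\mE\<\bar\xi,|D|\bar\xi\>\leq\frac{CTL^{2-\alpha}}{N\eta},
$$
where the expectation is over $\bar\xi$ only. The Efron--Stein inequality gives
\begin{align}
\mE|\psi(t)-\mE\psi(t)|\leq\frac{CTL^{2-\alpha}}{\eta\sqrt N}.\label{P2}
\end{align}

Consider the deterministic number
$$
a_N:=\frac1{2\pi}\int_\mR\chi(t/T)\e^{\ii tE}\hat p(t)\,\mE\psi(t)\dif t,
$$
which does not depend on $\lambda$. By (\ref{D1}), (\ref{P1}), (\ref{P2}) and $|\e^{\ii t\lambda}-\e^{\ii tE}|\leq2T\eta$,
\begin{align}
\varlimsup_{N\to\infty}\sup_{|\lambda-E|\leq\eta}\mE|\rho_N(\lambda)-a_N|\leq\frac CT+CT^2\eta^{\alpha/2}\leq C\eta^{\alpha/6}.\label{P3}
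\end{align}
By (\ref{DOS}), $\mE\rho_N$ is the density of the expected empirical spectral measure of $H_n$. Since $n/N\to1$, it follows from {\bf (G)} that
$$
\frac1{2\eta}\int_{E-\eta}^{E+\eta}\mE\rho_N(\lambda)\dif\lambda\longrightarrow\bar\rho_\eta:=\frac1{2\eta}\int_{E-\eta}^{E+\eta}\rho(\lambda)\dif\lambda.
$$
Together with (\ref{P3}), this gives $\varlimsup_N|a_N-\bar\rho_\eta|\leq C\eta^{\alpha/6}$. Using (\ref{P3}) once more, we obtain
$$
\varlimsup_{N\to\infty}\mE|\rho_N(\lambda_N)-\rho(E)|\leq C\eta^{\alpha/6}+|\bar\rho_\eta-\rho(E)|.
$$
The right hand side tends to zero as $\eta\downarrow0$, because $\rho$ is continuous at $E$.
\end{proof}

Now fix a nonnegative Lipschitz function $f$ with compact support. For a real symmetric matrix $B$, write
$$
\Xi(B):=\tr f\big(N(B-E)\big).
$$

\begin{lemma}\label{Le9}
Fix $x\in\mR$ and let $\lambda=E+x/N$. Then
$$
\lim_{N\to\infty}\mE\Big(\big(1\wedge|\Xi(H^\lambda)-f(x)-\Xi(H')|\big)\,p(\lambda+Q_\lambda)\Big)=0.
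$$
\end{lemma}
\begin{proof}
Write $A:=A_\lambda$ and $v:=A\xi$, which is almost surely nonzero. We first prove the deterministic bound
\begin{align}
|\Xi(H^\lambda)-f(x)-\Xi(H')|\leq C_{f,x}\frac{|A^2\xi|}N.\label{P4}
\end{align}
Let $V$ be the $(n-1)\times n$ matrix $(v,I)$. Then
$$
H^\lambda-\lambda=\begin{pmatrix}\<\xi,A\xi\>&\xi^{\mathsf T}\\ \xi&A^{-1}\end{pmatrix}=V^{\mathsf T}A^{-1}V.
$$
So the eigenvalues of $H^\lambda-\lambda$ are $0$ and the $n-1$ eigenvalues of $A^{-1}VV^{\mathsf T}=A^{-1}(I+vv^{\mathsf T})$.
The reciprocals of the latter are the eigenvalues of
$$
\tilde A:=(I+vv^{\mathsf T})^{-1/2}A(I+vv^{\mathsf T})^{-1/2}.
$$
Here $(I+vv^{\mathsf T})^{-1/2}=I-cP$, where $P$ is the orthogonal projection onto $v$ and $c=1-(1+|v|^2)^{-1/2}\leq1\wedge|v|$. Hence
$$
\|\tilde A-A\|_{\tr}=\|c^2PAP-cPA-cAP\|_{\tr}\leq3|Av|=3|A^2\xi|.
$$
Define $\tilde f(y):=f(x+1/y)$ for $y\neq0$, and $\tilde f(0):=0$. This function vanishes near $0$ and is Lipschitz on $\mR$. We have
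$$
\Xi(H^\lambda)-f(x)=\tr\tilde f(\tilde A/N),\qquad\Xi(H')=\tr\tilde f(A/N).
$$
By Lidskii's inequality, the $\ell^1$-distance between the ordered eigenvalues of two symmetric matrices is at most the trace norm of their difference.
This proves (\ref{P4}).

Let $\delta\in(0,1)$, and let $\Omega_\delta$ be the event that $H'$ has an eigenvalue within $\delta/N$ of $\lambda$. By (\ref{Weg}) for $H'$, we have $\mP(\Omega_\delta)\leq C\delta$ for large $N$.
Outside $\Omega_\delta$,
$$
\frac{|A^2\xi|^2}{N^2}=\<\xi,q(H')\xi\>,\qquad q(\nu):=\frac{1_{\{|\nu-\lambda|\geq\delta/N\}}}{N^2|\nu-\lambda|^4}.
$$
So (\ref{P4}) implies
$$
1\wedge|\Xi(H^\lambda)-f(x)-\Xi(H')|\leq1_{\Omega_\delta}+\delta+C_{f,x}\delta^{-2}Y_q.
$$
For large $N$ we have $q\leq CN^{-2}$ outside $J$. Since $0<s<1$,
$$
\int_Jq(\nu)^{s/2}\dif\nu\leq2N^{s-1}\int_\delta^Ny^{-2s}\dif y\longrightarrow0.
$$
Thus $\eps(q)\to0$. The event $\Omega_\delta$ depends only on $H'$, and $\rho_N(\lambda)\leq C$. By Lemma \ref{Le7}, the upper limit of the expectation in the statement is therefore at most $C\delta$.
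It remains to let $\delta\downarrow0$.
\end{proof}

{\bf Proof of Theorem \ref{Main}}: For $m\geq0$ and $t\in[0,1]$, put
$$
L_m(t):=\mE\e^{-t\Xi(H_{N-m})},\qquad c(t):=\rho(E)\int_\mR f(x)\e^{-tf(x)}\dif x.
$$
Let $n=N-m$. By permutation invariance, (\ref{SA}) and the substitution $\lambda=E+x/N$,
\begin{align*}
-L_m'(t)&=n\,\mE\sum_{\lambda\in\spec H_n}u_\lambda(1)^2f(N(\lambda-E))\,\e^{-t\Xi(H_n)}\\
&=\frac nN\int_\mR f(x)\,\mE\Big(p(\lambda+Q_\lambda)\e^{-t\Xi(H^\lambda)}\Big)\dif x.
\end{align*}
For large $N$, the last expectation is bounded by $C$ on the support of $f$. For fixed $x$, Lemmas \ref{Le9} and \ref{Le8} show that it equals
$$
\e^{-tf(x)}\,\mE\Big(\rho_N(\lambda)\e^{-t\Xi(H')}\Big)+o(1)=\e^{-tf(x)}\rho(E)L_{m+1}(t)+o(1),
$$
uniformly in $t\in[0,1]$. By dominated convergence, for each fixed $m$,
$$
L_m(t)=1-\int_0^tc(\tau)L_{m+1}(\tau)\dif\tau+o(1)
$$
uniformly in $t\in[0,1]$. Put
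$$
a:=\int_0^1c(t)\dif t=\rho(E)\int_\mR\big(1-\e^{-f(x)}\big)\dif x.
$$
Iterating the preceding relation $k$ times and using $0\leq L_k\leq1$, we obtain
$$
\varlimsup_{N\to\infty}\left|L_0(1)-\sum_{j=0}^{k-1}\frac{(-a)^j}{j!}\right|\leq\frac{a^k}{k!}.
$$
Letting $k\to\infty$, we conclude that
$$
\lim_{N\to\infty}\mE\exp\Big(-\sum_{\lambda\in\spec H}f(N(\lambda-E))\Big)=\exp\Big(-\rho(E)\int_\mR\big(1-\e^{-f(x)}\big)\dif x\Big).
$$
By (\ref{Weg}) and uniform approximation, this extends to all nonnegative continuous $f$ with compact support. The right hand side is the Laplace functional of the
Poisson process with intensity $\rho(E)$. Convergence of these functionals is equivalent to convergence in distribution for the vague topology (see \cite{Ka}). \qed

\vspace{5mm}

{\bf Example:} Let $\mE\e^{-uS}=\e^{-(2u)^{\alpha/2}}$. Then $\mE\e^{\ii tW_S}=\e^{-|t|^\alpha}$, and $H$ is the stable L\'evy matrix.
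The tail condition in {\bf (H)} is the classical tail asymptotics of a positive stable law, and
$$
\mE S^{-1/2}=\frac1{\sqrt\pi}\int_0^\infty u^{-1/2}\e^{-(2u)^{\alpha/2}}\dif u<\infty.
$$
One may also take $S=\alpha/Y$, where $Y$ has the chi-square law with $\alpha$ degrees of freedom. Then $\mP(S>u)=\mP(Y<\alpha/u)\sim cu^{-\alpha/2}$
and $\mE Y^{1/2}<\infty$. Hence Theorems \ref{Main} and \ref{Loc} also cover matrices with Student entries of $\alpha$ degrees of freedom.

\end{document}
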